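\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\Bbb}{\mathbb{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\bv}[1]{[\![ #1 ]\!]}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{A two element basis for large sets of reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Relative to an inaccessible cardinal, it is consistent that for every $n \geq 2$ there is a set of $\aleph_n$ reals which embeds, up to reversal, into every set of $\aleph_n$ reals. The same can hold for all regular cardinals from $\aleph_2$ up to any given bound, except for successors of cardinals of countable cofinality. From a weakly compact cardinal we obtain a cardinal $\kappa$ with $\aleph_1<\kappa<2^{\aleph_0}$ such that the linear orders of size $\kappa$ have a four element basis.
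\end{abstract}

\maketitle

\section{Introduction}

A \emph{basis} for a class of linear orders is a subclass such that every member of the class contains a copy of a member of the subclass. A \emph{real type} is an uncountable linear order which embeds into $\mathbb{R}$. The reverse of $L$ is denoted by $L^*$. The basis problem for uncountable linear orders goes back to the following theorem of Baumgartner.

\begin{thm}[\cite{B}]
Consistently, there is only one $\aleph_1$-dense real type up to isomorphism. In particular, the real types of size $\aleph_1$ can have a one element basis.
\end{thm}

Moore \cite{M} proved from the Proper Forcing Axiom that the linear orders of size $\aleph_1$ have a five element basis. Much less is known above $\aleph_1$. Baumgartner asked whether his theorem holds at $\aleph_2$. Moore and Todorcevic \cite{MT} and Krueger \cite{Kr} have isolated combinatorial principles aimed at this question, and Neeman has announced a positive answer from large cardinals. Inamdar and Rinot \cite{IR} showed that a special $\aleph_2$-Aronszajn tree rules out a small basis for the linear orders of size $\aleph_2$.

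There are also results about single orders. Lamei Ramandi \cite{LR}, looking for an analogue of Baumgartner's theorem at density $\aleph_1$, forced a Kurepa line which embeds into all of its Kurepa suborders. Cummings, Eisworth and Moore \cite{CEM} found minimal non-$\sigma$-scattered orders of every successor cardinality in $L$.

As far as we know, no finite basis has been obtained for the real types of any size above $\aleph_2$. We obtain one for many cardinals at once.

\begin{thm}\label{main}
Assume $\GCH$, $\mu$ is inaccessible and $\lambda>\mu$ is regular. There is a $\mu$-cc forcing extension in which $\mu=\aleph_1$, $2^{\aleph_0}\geq\lambda$ and the following holds. If $\kappa$ is regular, $\aleph_2\leq\kappa<\lambda$ and $\kappa$ is not the successor of a cardinal of countable cofinality, then there is a set of reals $X_\kappa$ such that $\{X_\kappa,X_\kappa^*\}$ is a basis for the real types of size $\kappa$.
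\end{thm}

For $\lambda>\mu^{+\omega}$ this covers all $\aleph_n$ with $n\geq 2$. Each $X_\kappa$ embeds into all of its suborders of size $\kappa$, because if $X_\kappa^*$ embeds into $X_\kappa$ then $X_\kappa$ embeds into $X_\kappa^*$.

The same forcing gives an analogue of Moore's theorem at a larger cardinal below the continuum.

\begin{thm}\label{four}
Relative to a weakly compact cardinal, it is consistent that there are a weakly inaccessible $\kappa<2^{\aleph_0}$ and a set of reals $X$ such that $\{\kappa,\kappa^*,X,X^*\}$ is a basis for the linear orders of size $\kappa$.
\end{thm}

We do not obtain a one element basis in Theorem \ref{main}, and we do not know whether its inaccessible cardinal is needed. Our method does not give Theorem \ref{four} with $\kappa=\aleph_2$.

The closest earlier ideas are the increasing sets of \cite{AS,ARS} and the preassignment of colors of \cite{ARS}, which was developed further in \cite{GN}. Before any embedding is added, each relevant name for a real receives a sign. The sign says in which direction the real moves when a condition is amalgamated with a copy of itself. Amalgamation of isomorphic conditions is also the mechanism behind \cite{Sh} and the chain condition argument of \cite{LR}. The difficulty here is that one sign must serve for all ways of copying, including those which involve the generic embeddings themselves.

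We deal with this by making the whole iteration invariant under a large group. Consistent signs exist by a Ramsey argument which uses \cite{HN} and the partite construction of \cite{NR}. We then add the signs generically, using a minimal flow of the group. The link between structural Ramsey theory and minimal flows is familiar from \cite{KPT}.

\section{Preliminaries}

This section contains the combinatorics of the index set of our forcing. Throughout the paper, $\GCH$ holds in the ground model and $\mu,\lambda$ are as in Theorem \ref{main}. A set is \emph{small} if its size is less than $\mu$.

We use the $\Delta$-system lemma in the following form. Suppose $\kappa$ is regular and uncountable and $\nu^{|Z|}<\kappa$ for all $\nu<\kappa$. Then among any $\kappa$ injections with domain $Z$ there are $\kappa$ which agree on some $R\subset Z$ and map $Z\setminus R$ to pairwise disjoint sets.

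We need two finite Ramsey theorems. A \emph{line} in $\Sigma^n$ is given by a nonempty set of variable coordinates and a letter from $\Sigma$ for each other coordinate. Its points are obtained by putting one letter in all variable coordinates.

\begin{thm}[\cite{HJ}]\label{HJ}
For every finite nonempty $\Sigma$ and every $r\in\omega$ there is $n$ such that every $r$-coloring of $\Sigma^n$ is constant on a line.
\end{thm}

\begin{thm}[\cite{HN}, see also \cite{EHN}]\label{HN}
Fix a language with symbols for relations and partial functions. For all finite linearly ordered structures $A,B$ and $r\in\omega$ there is a finite linearly ordered structure $C$ with the following property. For every $r$-coloring of the copies of $A$ in $C$, there is a copy of $B$ in $C$ in which all copies of $A$ have the same color. Here copies are substructures, so they are closed under the functions.
\end{thm}

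\begin{defn}
A \emph{system} is a set together with a family of triples $(\theta,a,b)$ of distinct elements, called \emph{edges}, such that:
\begin{itemize}
\item if $(\theta,a,b)$ is an edge then so is $(\theta,b,a)$, and
\item for all $\theta,a$ there is at most one edge $(\theta,a,b)$.
\end{itemize}
A subset $u$ is \emph{closed} if $b\in u$ whenever $(\theta,a,b)$ is an edge and $\theta,a\in u$. A \emph{homomorphism} is a map which takes edges to edges. An \emph{embedding} of systems is an isomorphism onto a closed subset.
\end{defn}

Thus every element $\theta$ carries a matching. Singletons, intersections of closed sets and homomorphic preimages of closed sets are closed. An infinite set has the same size as its closure.

Suppose that $A_i$ $(i\in I)$ are systems and that each $A_i\cap A_j$ is closed in both and has the same edges in both. Then $\bigcup_i A_i$, with the edges of the $A_i$, is a system in which each $A_i$ is closed. We say that it is obtained by \emph{gluing}. If $B_i\subset A_i$ are closed and $B_i\cap A_j=B_j\cap A_i$ for all $i,j$, then $\bigcup_i B_i$ is closed. When all pairwise intersections equal $u$, the union is the \emph{free amalgam} over $u$.

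Since $\lambda^{<\lambda}=\lambda$ and free amalgams exist, the usual construction of a homogeneous universal structure \cite{J} gives a system $\Omega$ of size $\lambda$ such that:
\begin{itemize}
\item if $u\subset\Omega$ is closed and is also a closed subsystem of a system $A$ of size less than $\lambda$, then $A$ embeds into $\Omega$ over $u$, and
\item every isomorphism between closed subsets of $\Omega$ of size less than $\lambda$ extends to an automorphism.
\end{itemize}
Let $\Gamma$ be the automorphism group of $\Omega$ and let $\Fix(u)$ be the pointwise stabilizer of $u$.

\begin{defn}
Let $u\subset t$ be small closed subsets of $\Omega$. An \emph{$m$-fan} for $(t,u)$ is a sequence $g_0,\dots,g_{m-1}$ in $\Fix(u)$ such that $\bigcup_i g_i[t]$ is closed and is the free amalgam of the sets $g_i[t]$ over $u$. We call $g$ a \emph{twin map} for $(t,u)$ if $(\mathrm{id},g)$ is a fan.
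\end{defn}

Fans exist for all $m$. Given two $m$-fans $\bar g,\bar g'$ for $(t,u)$, there is $h\in\Gamma$ with $hg_i\rest t=g_i'\rest t$ for all $i$. A subsequence of a fan is a fan, and $g_i^{-1}g_j$ is a twin map for $i\neq j$. If $Z\subset t$ is closed, then a fan for $(t,u)$ is a fan for $(Z,Z\cap u)$.

When $\Gamma$ acts on a set, $t\subset\Omega$ \emph{supports} an element $a$ if $\Fix(t)$ fixes $a$. If $t$ is a small closed support of $a$ and $s:t\to\Omega$ is an embedding, then $s(a)$ denotes $g(a)$ for any $g\in\Gamma$ extending $s$. A set with a $\Gamma$-action is \emph{tame} if every element has a small support and there are fewer than $\mu$ orbits. In a tame set there is a single bound below $\mu$ for the sizes of the supports needed. Note that $\Omega$ is tame.

\begin{lem}\label{tame}
Finite products and small unions of tame sets are tame. If $\mathcal A$ is tame and $\chi<\mu$ is infinite, then the subsets of $\mathcal A$ which have a support of size at most $\chi$ form a tame set.
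\end{lem}

\begin{proof}
Let $t$ be small and closed, and let $t_a$ be a small closed support of $a\in\mathcal A$. The $\Fix(t)$-orbit of $g(a)$ is determined by the isomorphism type of the closure of $t\cup g[t_a]$, with names for the elements of $t$ and for the values of $g\rest t_a$. Since $\mu$ is inaccessible, $\mathcal A$ has fewer than $\mu$ many $\Fix(t)$-orbits. This gives the statement on products. It also shows that $t$ supports fewer than $\mu$ subsets of $\mathcal A$. The last statement follows, since there are at most $2^\chi$ closed sets of size at most $\chi$ up to conjugacy. Unions are immediate.
\end{proof}

\begin{defn}
Let $t$ be a small system. A \emph{figure} over $t$ consists of a small system $D$, a homomorphism $\pi:D\to t$, and a finite indexed family of homomorphisms $s:t\to D$ with $\pi s=\mathrm{id}$, called \emph{sheets}. A figure is \emph{generated} if, up to isomorphism, it is obtained from $t$ with the single sheet $\mathrm{id}$ by finitely many of the following operations.
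\begin{itemize}
\item Take the free amalgam of two copies of $D$ over a closed subset, with the sheets of both copies. We call this \emph{doubling}.
\item Discard some sheets and pass to a closed subset containing the ranges of the remaining ones.
\end{itemize}
\end{defn}

Sheets are embeddings, and the set on which two sheets agree is closed in $t$. Both facts follow from the uniqueness of the third entry of an edge.

The \emph{product} of figures $D,D'$ over $t$ is $\{(x,x'):\pi(x)=\pi'(x')\}$, with coordinatewise edges and with all pairs of sheets as its sheets. A product of generated figures is generated. Indeed, doubling $D$ over $u$ doubles the product over the preimage of $u$, and similarly for the second operation.

\begin{lem}\label{ramsey}
Let $t$ be a small system and $r,l\in\omega$. For $j<l$ let $u_j\subset t$ be closed and let $\Zcal_j$ be a nonempty finite family of closed subsets of $t$. There is a generated figure over $t$, each of whose sheets is assigned a type $j<l$, such that:
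\begin{enumerate}
\item If $s,s'$ are distinct sheets of types $j,j'$, then the set on which they agree is contained in a member of $\Zcal_j$, and it has the same intersection with $u_j$ as with $u_{j'}$.
\item Suppose the maps $s\rest Z$, for $s$ of type $j$ and $Z\in\Zcal_j$, are colored with $r$ colors. Then there are sheets $s_j$ of type $j$, for $j<l$, such that $s_j\rest Z$ and $s_{j'}\rest Z$ have the same color whenever $Z\in\Zcal_j\cap\Zcal_{j'}$ and $Z\cap u_j=Z\cap u_{j'}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first find a figure $E$ with (1) and (2) which need not be generated. Let $\Zcal$ be the closure of $\bigcup_j\Zcal_j$ under binary intersections. Let $B_j$ be the finite lattice which consists of a top element $\top_j$ and the pairs $(j,Z)$, ordered by inclusion, where $Z\in\Zcal$ is contained in a member of $\Zcal_j$. The \emph{name} of $\top_j$ is $j$, and the name of $(j,Z)$ is $(Z,Z\cap u_j)$.

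Let $B$ be the disjoint union of the $B_j$. Equip it with a unary predicate for each name, with the partial operation of join within each $B_j$, and for each $Z\in\Zcal$ with the partial function sending every $v\geq(j,Z)$ to $(j,Z)$. Order $B$ linearly, first by name and then by $j$. The elements below $(j,Z)$ in the lattice form a substructure whose isomorphism type depends only on the name of $(j,Z)$. Apply Theorem \ref{HN} once for each name. We get a finite $C$ such that for every $r$-coloring of the elements of $C$, there is a copy of $B$ on which the color depends only on the name.

For $x\in\bigcup\Zcal$ let $Z(x)$ be the least member of $\Zcal$ containing $x$. For every embedding $e:B_j\to C$ define a map $s_e$ on $t$, of type $j$, by
\[
s_e(x)=\begin{cases}
(e(j,Z(x)),x)&\text{if }x\in\bigcup\Zcal_j,\\
(e(\top_j),x)&\text{otherwise.}
\end{cases}
\]
Let $e\neq e'$ have types $j,j'$. The intersection of their ranges is closed under the functions. It contains no top element, since a top element determines the embedding. So it is either empty or the set of elements below one element, whose name is $(Z,Z\cap u_j)=(Z,Z\cap u_{j'})$ for some $Z$. Accordingly $s_e$ and $s_{e'}$ agree nowhere, or exactly on $Z$.

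Gluing the copies $s_e[t]$ of $t$ therefore gives a figure $E$ satisfying (1). For $Z\in\Zcal_j$, the map $s_e\rest Z$ is determined by the element $e(j,Z)$. So (2) follows from the choice of $C$.

Next we build a finite sequence of generated figures $D$. Each comes with a homomorphism $\varphi:D\to E$ which commutes with the projections to $t$. Each sheet $s$ of $D$ lies over a sheet $\varphi s$ of $E$, from which it takes its type. Begin with the disjoint union $D_0$ of one copy of $t$ for each sheet of $E$. It is generated, by doubling over $\emptyset$. We make one step for each pair $(s_0,Z)$, where $s_0$ is a sheet of $E$ of some type $j$ and $Z\in\Zcal_j$.

Given $D$, let $G=\varphi^{-1}[s_0[Z]]$, which is closed. Let $\Sigma$ be the set of sheets $s$ of $D$ with $\varphi s\rest Z=s_0\rest Z$. Take $n$ from Theorem \ref{HJ} for $\Sigma$ and $r$. Let $D^n$ be the $n$-fold product of the figure $D$, and let $G^n$ be the closed set of its elements with all coordinates in $G$. A line $L$ in $\Sigma^n$ induces a map $L:D\to D^n$. It puts $x$ in the variable coordinates and $s(\pi(x))$ in a coordinate with letter $s$. This map is an embedding, it takes sheets to sheets, and $L[G]\subset G^n$.

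Form $D'$ from $G^n$ by freely attaching, for each line $L$, a copy of $D$ along $L\rest G$. The sheets of $D'$ are those of the attached copies. This figure is generated: starting from $D^n$, double successively over each $L[G]$, and keep $G^n$ together with the new copy of $L[D]$ from each doubling. Define $\varphi$ as before on each copy of $D$, and as $s_0\pi$ on $G^n$. These definitions agree where they overlap.

Property (1) is preserved. Its second part is inherited from $E$ through $\varphi$. For the first part, suppose that $s$ and $s'$ belong to different copies of $D$. Wherever they agree, their value lies in $G^n$, so the value of $\varphi s$ lies in $s_0[Z]$. If $\varphi s$ is the sheet $s_0$, then $Z$ is the required member of $\Zcal_j$. Otherwise use (1) for $\varphi s$ and $s_0$.

Finally, take a coloring for the last figure and extend it arbitrarily to all restrictions of its sheets. Each word in $\Sigma^n$ determines a map $Z\to G^n$. Hence Theorem \ref{HJ} gives a copy of $D$ in $D'$ in which all $s\rest Z$ with $s\in\Sigma$ have the same color. Going back through all the steps, we reach a copy of $D_0$ in which the color of each relevant $s\rest Z$ depends only on $\varphi s\rest Z$. Now (2) follows from (2) for $E$.
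\end{proof}

\section{Proof of the theorems}

Let $\Bbb$ be a complete Boolean algebra on which $\Gamma$ acts by automorphisms. We identify a $\Bbb$-name $y$ for a real with the function $q\mapsto\bv{y<q}$ on $\mathbb{Q}$. So $\Gamma$ acts on these names.

\begin{defn}
A \emph{cell} is a triple $c=(Z_c,\rho_c,y_c)$ such that $\rho_c\subset Z_c$ are small closed sets, $y_c$ is a name for a real supported by $Z_c$, and $\bv{y_c=g(y_c)}=0$ for twin maps $g$ for $(Z_c,\rho_c)$. A closed set $u$ \emph{moves} $c$ if $Z_c\cap u=\rho_c$. A \emph{signing} is a finite partial function from cells to $\{1,-1\}$.

Let $b\in\Bbb$ have a small support, let $\sigma$ be a signing and let $u$ be small and closed. Choose a small closed $t\supset u$ which supports $b$ and contains $Z_c$ for all $c\in\dom(\sigma)$, and choose an $m$-fan $\bar g$ for $(t,u)$. We say that $(b,\sigma)$ is \emph{$m$-movable over $u$} if
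\begin{equation}\label{event}
\bigwedge_{i<m}g_i(b)\ \wedge\ \bigwedge_{c}\bv{\sigma(c)g_0(y_c)<\dots<\sigma(c)g_{m-1}(y_c)}
\end{equation}
is nonzero, where $c$ ranges over the cells in $\dom(\sigma)$ which are moved by $u$.
\end{defn}

By the remarks on fans, movability does not depend on $t$ or $\bar g$. It is invariant under $\Gamma$. It is preserved when $b$ is increased and when $\sigma$ or $m$ is decreased.

\begin{defn}\label{directed}
Let $\Ccal$ be a tame invariant set of cells and let $k:\Ccal\to\Bbb$ be equivariant. We read $k(c)$ as ``$c$ is positive''. An element $b$ \emph{forces} a signing $\sigma$ if $\dom(\sigma)\subset\Ccal$, $b\leq k(c)$ when $\sigma(c)=1$, and $b\wedge k(c)=0$ when $\sigma(c)=-1$. The triple $(\Bbb,\Ccal,k)$ is a \emph{signed algebra} if $\Bbb$ is tame and the following hold.
\begin{itemize}
\item[(T)] If $b\neq0$ forces $\sigma$, then $(b,\sigma)$ is $2$-movable over every small closed set.
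\item[(M)] For $i<n$ let $t_i$ be a small closed support of $b_i$ and let $g_i\in\Gamma$. If $\bigcup_i g_i\rest t_i$ is an injective function and $\bigwedge_i b_i\neq0$, then $\bigwedge_i g_i(b_i)\neq0$.
\end{itemize}
A signed algebra \emph{extends} another if the latter is a complete subalgebra with the same action, and its cells and its map $k$ are retained.
\end{defn}

The injection in (M) need not respect edges which lie in no single $t_i$.

\begin{lem}\label{basic}
Let $(\Bbb,\Ccal,k)$ be a signed algebra and $b\neq 0$.
\begin{enumerate}
\item If $b$ forces $\sigma$, then $(b,\sigma)$ is $m$-movable over every small closed set, for all $m$.
\item Let $t$ be a small closed support of $b$ and let $s_i$ $(i<n)$ be sheets of a generated figure over $t$. Let $f_i:t\to\Omega$ be embeddings such that $f_i(x)=f_j(x')$ if and only if $s_i(x)=s_j(x')$. Then $\bigwedge_i f_i(b)\neq0$.
\end{enumerate}
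\end{lem}

\begin{proof}
For (1), suppose that \eqref{event} is nonzero. Strengthen it so that, for each moved $c$, it places the reals $g_i(y_c)$ in pairwise disjoint rational intervals. Apply (T) to this element, the signing $\bigcup_i g_i(\sigma)$ and a twin map $g$ for $(\bigcup_i g_i[t],u)$. The fan $g_0,gg_0,g_1,gg_1,\dots$ then witnesses $2m$-movability.

For (2), embed the figure into $\Omega$. The meet of $s(b)$ over all sheets $s$ is nonzero, by induction on the generation of the figure, using (T) at each doubling. Now apply (M).
\end{proof}

We will verify (T) and (M) on dense sets of conditions. Each forcing below comes with an invariant relation ``the small closed set $t$ \emph{carries} the condition $q$''. This relation implies that $t$ supports $q$, and it holds for all sufficiently large $t$.

\begin{lem}\label{completion}
Let $Q$ be a tame poset on which $\Gamma$ acts by automorphisms, and let $\Bbb$ be its completion. Let $\Ccal$ be a tame invariant set of cells and let $k:\Ccal\to\Bbb$ be equivariant. Assume that {\rm(T)} holds for $b\in Q$, and that {\rm(M)} holds when $b_i\in Q$ is carried by $t_i$. Then $(\Bbb,\Ccal,k)$ is a signed algebra, and $\Bbb$ has the $\chi$-cc for some $\chi<\mu$.
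\end{lem}

\begin{proof}
By density, (T) holds for all elements with a small support. We check (M) for such elements. Take $q\in Q$ below $\bigwedge_i b_i$, carried by some $T_0\supset\bigcup_i t_i$. Recursively let $h_i$ be a twin map for $(T_i,t_i)$ and let $T_{i+1}=T_i\cup h_i[T_i]$. Repeated use of (T) gives $\bigwedge_i h_i(q)\neq0$. Moreover $h_i(q)\leq b_i$, and $h_i(q)$ is carried by $t_i'=h_i[T_0]\supset t_i$. The sets $t_i'\setminus t_i$ are disjoint from each other and from $\bigcup_j t_j$.

By composing $g_i$ with a suitable twin map over $g_i[t_i]$, we may assume that the sets $g_i[t_i'\setminus t_i]$ are disjoint from each other and from $\bigcup_j g_j[t_j]$. Then $\bigcup_i g_i\rest t_i'$ is injective. Hence
\[
0\neq\bigwedge_i g_ih_i(q)\leq\bigwedge_i g_i(b_i).
\]

Let $\nu<\mu$ be infinite and bound both the number of orbits of $Q$ and the sizes of supports. By the $\Delta$-system lemma, among any $(2^\nu)^+$ conditions there are two of the form $q,h(q)$, where $t$ is a small closed support of $q$ and $h$ fixes $u=t\cap h[t]$ pointwise. If $g$ is a twin map for $(t,u)$, then $q\wedge g(q)\neq0$ by (T). So $q\wedge h(q)\neq0$ by (M). Thus $\Bbb$ has the $(2^\nu)^+$-cc, and each of its elements has a support of size at most $2^\nu$. An element of $\Bbb$ is determined by the set of conditions below it, so $\Bbb$ is tame by Lemma \ref{tame}.
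\end{proof}

The next lemma is the main step.

\begin{lem}\label{signs}
Let $(\Bbb,\Ccal,k)$ be a signed algebra and let $\Ncal$ be a tame invariant set of cells disjoint from $\Ccal$. Then $(\Bbb,\Ccal,k)$ has an extension whose set of cells is $\Ccal\cup\Ncal$.
\end{lem}

\begin{proof}
Let $S$ be the Stone space of $\Bbb$. The group $\Gamma$ acts by homeomorphisms on the compact space $S\times\{1,-1\}^{\Ncal}$. For $b\in\Bbb$ and a signing $\tau$ with $\dom(\tau)\subset\Ncal$, let $[b,\tau]$ be the clopen set of all $(U,K)$ with $b\in U$ and $\tau\subset K$. Call $(b,\tau)$ \emph{blocked} if there are $m$, $u$ and a signing $\sigma$ forced by $b$ such that $(b,\sigma\cup\tau)$ is not $m$-movable over $u$. Let $\Xcal_0$ be the set of points which lie in no $[b,\tau]$ with $(b,\tau)$ blocked. It is closed and invariant.

\medskip\noindent\emph{Step 1. $\Xcal_0$ projects onto $S$.}
Suppose not. By compactness there are blocked pairs $(b_j,\tau_j)$ for $j<l$ such that $b=\bigwedge_j b_j\neq0$ and every signing with domain $F=\bigcup_j\dom(\tau_j)$ extends some $\tau_j$. Let $m,u_j,\sigma_j$ witness that these pairs are blocked, and let $\sigma=\bigcup_j\sigma_j$. Let $t$ be a small closed set which supports $b$ and contains all $u_j$ and all $Z_c$ for $c\in F\cup\dom(\sigma)$. Apply Lemma \ref{ramsey} with $r=3^{|F|}$ and
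\[
\Zcal_j=\{\emptyset\}\cup\{Z_c: c\in F\text{ is moved by }u_j\}.
\]

Let $D$ be the system obtained by gluing the sheets of the resulting figure, so that $D$ has no other elements or edges. Regard $D$ as a closed subset of $\Omega$. Let $v$ be the union of the sets $s[u_j]$, where $s$ is a sheet and $j$ is its type. By Lemma \ref{ramsey}(1), $v$ is closed and $s^{-1}[v]=u_j$ for $s$ of type $j$.

By Lemma \ref{basic}(2), $b^*=\bigwedge_s s(b)$ is nonzero. It forces $\sigma^*=\bigcup_s s(\sigma)$. By Lemma \ref{basic}(1), for arbitrarily long fans $\bar g$ for $(D,v)$ the element \eqref{event} for $(b^*,\sigma^*)$ is nonzero. If $c\in F$ and $v$ moves $s(c)$, then the reals $g_is(y_c)$ are forced to be pairwise distinct, by the definition of a cell. Strengthen the element so that it decides all these comparisons. By Ramsey's theorem we may pass to a subfan of length $m$ on which each of these finitely many sequences of reals is monotone.

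Color a map $s\rest Z$ by recording, for each $c\in F$ with $Z_c=Z$ such that $v$ moves $s(c)$, the direction of the corresponding sequence. Let $s_j$ $(j<l)$ be given by Lemma \ref{ramsey}(2). Then there is $\tau:F\to\{1,-1\}$ such that the sequence for $s_j(c)$ has direction $\tau(c)$ whenever $u_j$ moves $c$. Choose $j$ with $\tau_j\subset\tau$. Our fan shows that $(s_j(b),s_j(\sigma\cup\tau_j))$ is $m$-movable over $s_j[u_j]$. This contradicts the choice of $m,u_j,\sigma_j$.

\medskip\noindent\emph{Step 2. The forcing.}
By compactness and Zorn's lemma, fix $\Xcal\subset\Xcal_0$ which is minimal among the closed invariant sets projecting onto $S$. Let $Q$ consist of the pairs $(b,\tau)$ such that $b\neq0$ and every $U\ni b$ is in the projection of $\Xcal\cap[b,\tau]$. We let $(b',\tau')\leq(b,\tau)$ if $b'\leq b$ and $\tau'\supset\tau$. A set carries $(b,\tau)$ if it supports $b$ and contains $Z_c$ for all $c\in\dom(\tau)$. The poset $Q$ is tame, and $b\mapsto(b,\emptyset)$ is a complete embedding. We use two facts.
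\begin{itemize}
\item[(a)] If $(b,\tau)\in Q$ and $\Xcal\cap[b,\tau]$ is covered by finitely many sets $[b_i,\tau_i]$, then for some $i$ there is $b'\leq b\wedge b_i$ with $(b',\tau\cup\tau_i)\in Q$.
\item[(b)] If $(b,\tau)\in Q$, then there are $p\neq0$ and $h_0,\dots,h_{l-1}\in\Gamma$ such that $\Xcal\cap[p,\emptyset]\subset\bigcup_{j<l}h_j([b,\tau])$.
\end{itemize}
For (a), the projections of the sets $\Xcal\cap[b,\tau]\cap[b_i,\tau_i]$ are closed and cover a nonempty open set. So one of them has nonempty interior. For (b), remove all translates of $[b,\tau]$ from $\Xcal$. By minimality, the projection of the remainder is a proper closed subset of $S$. Choose a nonzero $p$ whose clopen set is disjoint from it, and use compactness.

By (a), each $c\in\Ncal$ lies in $\dom(\tau)$ for densely many $(b,\tau)$. Let $k(c)$ be the join of the conditions with $\tau(c)=1$. It remains to check the hypotheses of Lemma \ref{completion}.

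\medskip\noindent\emph{Step 3. Property {\rm(T)}.}
It suffices to show that $(q,\sigma\cup\tau)$ is $2$-movable over $u$, where $q=(b,\tau)\in Q$ and $\sigma$ is a signing on $\Ccal$ forced by $b$. Let $t\supset u$ carry $q$ and contain $Z_c$ for all $c\in\dom(\sigma)$. Take $p$ and $h_j$ $(j<l)$ from (b). Let $T$ be a small closed support of $p$ containing every $h_j[t]$. Put $m=2l^2$.

For $n<m$ we construct a figure $D_n$ over $T$, closed in $\Omega$, with projection $\pi_n$. Its sheets are the restrictions of automorphisms $s_w$, for $w\in m^n$. We also construct a function $e_n:m^n\to l$ and a condition $q_n=(p_n,\tau_n)\in Q$ such that for all $w\in m^n$,
\[
p_n\leq s_w(p)\quad\text{and}\quad q_n\leq s_wh_{e_n(w)}(q).
\]

Start with $D_0=T$, $s_\emptyset=\mathrm{id}$ and $p_0'=p$. Suppose that $D_n$ and a nonzero $p_n'\leq\bigwedge_w s_w(p)$ are given. For every $w$, each point of $\Xcal\cap[p_n',\emptyset]$ lies in $s_wh_j([b,\tau])$ for some $j$. So (a) gives $e_n$ and $q_n$ with $p_n\leq p_n'$. Let $j_n$ be a most frequent value of $e_n$, and put
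\[
v_n=\pi_n^{-1}[h_{j_n}[u]],\qquad
\sigma_n=\bigcup\{s_wh_{j_n}(\sigma\cup\tau):e_n(w)=j_n\}.
\]
The pair $q_n$ is not blocked, since $[p_n,\tau_n]$ meets $\Xcal$. Hence $(p_n,\sigma_n)$ is $m$-movable over $v_n$. Let $\bar g^n$ be a fan witnessing this, for a set which contains $D_n$, and let $p_{n+1}'$ be the element \eqref{event}. Put $D_{n+1}=\bigcup_i g_i^n[D_n]$, $\pi_{n+1}(g^n_i(x))=\pi_n(x)$ and $s_{w^\frown i}=g_i^ns_w$.

Each set $A_n=\{w\in m^m:e_n(w\rest n)=j_n\}$ has density at least $1/l$. Some $j$ occurs as $j_n$ for $2l$ values of $n$. The densities of these $2l$ sets sum to at least $2$, and they form fewer than $m$ pairs. So for two of them, with indices $n<n'$, the density of $A_n\cap A_{n'}$ exceeds $1/m$. Therefore $A_n\cap A_{n'}$ contains $w,w'$ which differ only at coordinate $n$, say with $w(n)<w'(n)$.

Let $f=s_{w\rest n'}h_j$ and $f'=s_{w'\rest n'}h_j$. Then $q_{n'}$ is below both $f(q)$ and $f'(q)$. For some $\gamma\in\Gamma$ we have
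\[
f=\gamma g^n_{w(n)}s_{w\rest n}h_j,\qquad
f'=\gamma g^n_{w'(n)}s_{w\rest n}h_j,\qquad
p_{n'}\leq\gamma(p'_{n+1}).
\]
The preimage of $v_n$ under $s_{w\rest n}h_j\rest t$ is $u$. So $f^{-1}f'$ is a twin map for $(t,u)$. Since $e_n(w\rest n)=j$, the element $p_{n'}$ forces $\varepsilon f(y_c)<\varepsilon f'(y_c)$ whenever $u$ moves $c$ and $(\sigma\cup\tau)(c)=\varepsilon$. Thus $f^{-1}(q_{n'})$ witnesses the required movability.

\medskip\noindent\emph{Step 4. Property {\rm(M)}.}
Let $q_i=(b_i,\tau_i)$ be carried by $t_i$ for $i<n$, and let $q$ be a common extension. Suppose that $\bigcup_i g_i\rest t_i$ is injective, and let $H$ be the closure of its range. Apply (b) to $q$ to get $p$ and $h_j$ $(j<l)$. Let $T$ be a small closed support of $p$ containing all $h_j[t_i]$. Apply Lemma \ref{ramsey} to $T$ with $r=2^{ln}$ and $l+1$ types, with all $u_j$ empty, and with
\[
\Zcal_j=\{h_j[t_i]:i<n\}\quad(j<l),\qquad \Zcal_l=\bigcup_{j<l}\Zcal_j.
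\]

Keep the sheets of type $l$. Replace each sheet $s$ of type $j<l$ by a copy $H_s$ of $H$. In this copy, $g_i(x)$ is identified with $sh_j(x)$ for all $i<n$ and $x\in t_i$, and the other elements are new. By Lemma \ref{ramsey}(1), any two of these pieces meet in a set which is closed in both and has the same edges in both. So we can glue them, and we regard the result as a closed subset of $\Omega$. By Lemma \ref{basic}(2), the meet $p^*$ of $s(p)$ over the sheets $s$ of type $l$ is nonzero.

Let $z\in\Xcal\cap[p^*,\emptyset]$. Color $s\rest Z$ by the set of pairs $(j,i)$ such that $Z=h_j[t_i]$ and $z$ lies in the image of $[b_i,\tau_i]$ under the embedding $sh_j\rest t_i$. Let $s_0,\dots,s_l$ be given by Lemma \ref{ramsey}(2). By (b), there is $j<l$ such that $z$ lies in the image of $[b_i,\tau_i]$ under $s_lh_j\rest t_i$ for every $i$. The same is then true with $s_j$ in place of $s_l$.

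For each copy $H_s$, fix an automorphism $f_s$ extending the isomorphism $H\to H_s$. We have shown that the finitely many sets $\bigcap_i f_sg_i([b_i,\tau_i])$ cover $\Xcal\cap[p^*,\emptyset]$. By (a), for some $s$ the conditions $f_sg_i(q_i)$ have a common extension. Hence so do the $g_i(q_i)$.
\end{proof}

We turn to the forcing which adds embeddings of linear orders. If $\rho$ is closed, a \emph{$\rho$-component} is a connected component of the graph on $\Omega\setminus\rho$ in which $a,b$ are adjacent when $(\theta,a,b)$ is an edge for some $\theta\in\rho$. A closed set $u\supset\rho$ either contains a given $\rho$-component or is disjoint from it.

\begin{defn}\label{Q}
Let $(\Bbb,\Ccal,k)$ be a signed algebra and let $\chi<\mu$ be infinite. A \emph{request} is a pair $R=(\rho,\Ecal)$ such that:
\begin{itemize}
\item $\rho$ is closed and $|\rho|\leq\chi$,
\item $\Ecal\subset\Ccal\times\Ccal$ is invariant under $\Fix(\rho)$, and
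\item if $(c,d)\in\Ecal$, then $\rho_c\cup\rho_d\subset\rho$, and $(Z_c\setminus\rho_c)\cup(Z_d\setminus\rho_d)$ is contained in one $\rho$-component.
\end{itemize}
The poset $Q(\Bbb,\chi)$ consists of the triples $(b,E,f)$ such that:
\begin{enumerate}
\item $b\in\Bbb$ is nonzero and $f$ is a finite partial function from $\omega$ to $\chi$,
\item $E$ is a finite set of triples $(R,c,d)$, where $R=(\rho,\Ecal)$ is a request, $(c,d)\in\Ecal$ and $b\leq k(c)\wedge k(d)$, and
\item if $(R,c,d)$ and $(R,c',d')$ are distinct members of $E$, then $b$ forces $(y_c-y_{c'})(y_d-y_{d'})>0$.
\end{enumerate}
A condition is extended by decreasing $b$ and enlarging $E$ and $f$.
\end{defn}

\begin{lem}\label{requests}
The completion of $Q(\Bbb,\chi)$, with the same $\Ccal$ and $k$, is a signed algebra extending $(\Bbb,\Ccal,k)$.
\end{lem}

\begin{proof}
The poset is tame by Lemma \ref{tame}, and $b\mapsto(b,\emptyset,\emptyset)$ is a complete embedding. A set carries $(b,E,f)$ if it supports $b$ and contains $\rho$, $Z_c$ and $Z_d$ for all $((\rho,\Ecal),c,d)\in E$.

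For (T), let $(b,E,f)$ force $\sigma$. Then $b$ forces $\sigma$, and we may assume that $\sigma$ assigns $1$ to all cells occurring in $E$. We may also assume that $b$ places the reals of these cells in rational intervals which witness (3). Let $g$ be a twin map for $(t,u)$, where $t$ is large enough. Let $b'\neq0$ be the element \eqref{event} for $(b,\sigma)$ and the fan $(\mathrm{id},g)$. It suffices to see that $(b',E\cup g(E),f)$ is a condition.

Let $R=(\rho,\Ecal)$ occur in $E$. If $\rho\not\subset u$, then $g(R)$ does not occur in $E$ and $R$ does not occur in $g(E)$. If $\rho\subset u$, then $g(R)=R$. In this case the rational intervals give (3) for one triple and the $g$-image of another. It remains to compare $(R,c,d)$ with its own image. If $u$ contains the relevant $\rho$-component, the two are equal. Otherwise $u$ moves both $c$ and $d$, so $b'$ forces $y_c<g(y_c)$ and $y_d<g(y_d)$.

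For (M), let the conditions $(b_i,E_i,f_i)$ be carried by $t_i$ and have a common extension. Choose $b_i'\leq b_i$ with $\bigwedge_i b_i'\neq0$, by placing the reals of $E_i$ in rational intervals which witness (3) for $\bigcup_i E_i$. Each $b_i'$ is still supported by $t_i$. If $\bigcup_i g_i\rest t_i$ is injective, then $b''=\bigwedge_i g_i(b_i')$ is nonzero by (M) for $\Bbb$. The maps $g_i$ preserve all equalities and inequalities between the requests and between the cells occurring in the $E_i$. So $(b'',\bigcup_i g_i(E_i),\bigcup_i f_i)$ is a condition.
\end{proof}

\begin{defn}\label{iteration}
We define an increasing sequence of signed algebras $\Bbb_\xi$ for $\xi<\mu$.

Let $\Bbb_0$ be the completion of the poset of finite partial functions from $\Omega$ to open rational intervals, which adds Cohen reals $x_a$ for $a\in\Omega$. Its cells are $c_a=(\{a\},\emptyset,x_a)$, with $k(c_a)=1$. On conditions, (M) is clear. Property (T) holds because we can shrink intervals to force $x_a<x_{g(a)}$ for finitely many $a\notin u$.

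Given $\Bbb_\xi$, fix an infinite $\chi_\xi<\mu$, with $\chi_\xi\geq|\xi|$, such that all elements of $\Bbb_\xi$ have supports of size at most $\chi_\xi$. Use Lemma \ref{signs} to get an extension $\Bbb_\xi'$ whose cells include all cells $c$ over $\Bbb_\xi$ with $|Z_c|\leq\chi_\xi$. Fix $\chi_\xi'$ with $\chi_\xi\leq\chi_\xi'<\mu$ such that all elements of $\Bbb_\xi'$ have supports of size at most $\chi_\xi'$. Let $\Bbb_{\xi+1}$ be the completion of $Q(\Bbb_\xi',(\chi_\xi')^+)$.

At a limit $\xi$, let $\Bbb_\xi$ be the completion of the union of the earlier algebras, with the union of the earlier sets of cells. It is a signed algebra by Lemma \ref{completion}. Finally, let $\Bbb_\mu=\bigcup_{\xi<\mu}\Bbb_\xi$.
\end{defn}

Every $\Bbb_\xi$ with $\xi<\mu$ has the $\mu$-cc, and we take direct limits everywhere. So $\Bbb_\mu$ has the $\mu$-cc and is complete, and every name for a real is a $\Bbb_\xi$-name for some $\xi<\mu$. The third coordinates in Definition \ref{Q} make every ordinal below $\mu$ countable. Hence $\Bbb_\mu$ forces $\mu=\aleph_1$ and $2^{\aleph_0}\geq\lambda$. For $A\subset\Omega$ let $X(A)=\{x_a:a\in A\}$.

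\begin{lem}\label{embed}
Let $\xi<\mu\leq\kappa<\lambda$, and let $c=(Z,\rho,y)$ be one of the cells of the signed algebra $\Bbb_\xi'$, with $|Z|\leq\chi_\xi$. Suppose that $g_\nu\in\Fix(\rho)$ for $\nu<\kappa$ and that the sets $g_\nu[Z\setminus\rho]$ are pairwise disjoint. Let $A\subset\Omega$ have size $\kappa$ and be disjoint from all $g_\nu[Z]$. Then $k(c)$ forces that $X(A)$ embeds into $\{g_\nu(y):\nu<\kappa\}$.
\end{lem}

\begin{proof}
Let $\chi=\chi_\xi'$. Enumerate the $g_\nu$ without repetitions as $g_{a,\beta}$, for $a\in A$ and $\beta<\chi^+$. Let $W$ be the closure of $A\cup\bigcup_\nu g_\nu[Z]$. Add to $W$ new elements $\theta_{\beta,z}$ for $\beta<\chi^+$ and $z\in Z\setminus\rho$, together with the edges
\[
(\theta_{\beta,z},a,g_{a,\beta}(z))\qquad(a\in A)
\]
and their reverses. The result is a system in which $W$ is closed, and we embed it into $\Omega$ over $W$. Then $\rho^+=\rho\cup\{\theta_{\beta,z}:\beta<\chi^+,\ z\in Z\setminus\rho\}$ is closed. Let $\Ecal$ be the set of all $\Fix(\rho^+)$-conjugates of the pairs $(c_a,g_{a,\beta}(c))$. Then $R=(\rho^+,\Ecal)$ is a request.

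Suppose that $h\in\Fix(\rho^+)$ and $h(a')=a$ for some $a,a'\in A$. The new edges show that $hg_{a',\beta}$ and $g_{a,\beta}$ agree on $Z$. So for $a\in A$, the only members of $\Ecal$ with first entry $c_a$ are the pairs $(c_a,g_{a,\beta}(c))$.

In the extension by $\Bbb_\xi'$, let
\begin{align*}
Y&=\{h(y):h\in\Fix(\rho)\text{ and }h(c)\text{ is positive}\},\\
Y_a&=\{g_{a,\beta}(y):\beta<\chi^+\text{ and }g_{a,\beta}(c)\text{ is positive}\}.
\end{align*}
We claim that every point of $Y$ is a limit of $Y$ from both sides, and that each $Y_a$ is dense in $Y$.

Let $I$ be an open rational interval and let $b_I=k(c)\wedge\bv{y\in I}$. Suppose that $p\in\Bbb_\xi'$ and $0\neq p\leq h(b_I)$, where $h\in\Fix(\rho)$. Let $t\supset h[Z]$ be a closed support of $p$ of size at most $\chi$, and let $g$ be a twin map for $(t,\rho)$. By (T),
\[
p\wedge g(p)\wedge\bv{h(y)<gh(y)}\neq0.
\]
So an extension of $p$ forces that $Y\cap I$ has a point above $h(y)$. Applying $g^{-1}$ gives an extension of $p$ which forces that it has a point below $h(y)$.

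We also have $p\wedge gh(b_I)\neq0$, with $t\cap gh[Z]=\rho$. Given $a\in A$, choose $\beta$ such that $t\cap g_{a,\beta}[Z]=\rho$. By (M), $p\wedge g_{a,\beta}(b_I)\neq0$. So an extension of $p$ forces that $Y_a$ meets $I$. This proves the claim.

Let $(b,E,f)$ be a condition with $b\leq k(c)$, and let $a\in A$ be such that $E$ has no triple of the form $(R,c_a,d)$. Work in an extension by a generic filter on $\Bbb_\xi'$ containing $b$. The triples for $R$ in $E$ define a finite increasing function from some Cohen reals, all different from $x_a$, into the nonempty set $Y$. By the claim, we can extend it to an increasing function by sending $x_a$ to a point of $Y_a$. Thus densely many conditions below $k(c)$ contain a triple $(R,c_a,g_{a,\beta}(c))$. These triples of the generic filter define the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We force with $\Bbb_\mu$. Let $\kappa$ be as in the statement. In the ground model, $\kappa>\mu$ is regular and is not the successor of a cardinal of cofinality less than $\mu$. So $\nu^\chi<\kappa$ for all $\nu<\kappa$ and $\chi<\mu$. Fix $A\subset\Omega$ of size $\kappa$ in the ground model, and let $X_\kappa=X(A)$.

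Suppose that $p$ forces $\dot Y$ to be a set of $\kappa$ reals. Choose names $y_\nu$ $(\nu<\kappa)$ for reals which $p$ forces to be in $\dot Y$ and which are forced by $1$ to be pairwise distinct. Below the complement of $p$ we can use Cohen reals for this. After thinning out, all $y_\nu$ are $\Bbb_\xi$-names for a single $\xi$, with closed supports $Z_\nu$ of size at most $\chi_\xi$. By Lemma \ref{tame} and the $\Delta$-system lemma, we may further assume that the $Z_\nu$ form a $\Delta$-system with root $\rho$, and that $(Z_\nu,y_\nu)=g_\nu(Z_0,y_0)$ for some $g_\nu\in\Fix(\rho)$. The root is closed, being an intersection of closed sets.

We check that $c=(Z_0,\rho,y_0)$ is a cell. Let $W$ be the closure of $\bigcup_\nu Z_\nu$. Choose $g\in\Fix(\rho)$ such that $W\cup g[Z_0]$ is closed and is the free amalgam of $W$ and $g[Z_0]$ over $\rho$. Then $g$ is a twin map for $(Z_0,\rho)$. For each $\nu$ there is an automorphism which agrees with $g_\nu$ on $Z_0$ and fixes $g[Z_0]$ pointwise. So if $\bv{y_0=g(y_0)}$ were nonzero, all $\bv{y_\nu=g(y_0)}$ would be nonzero. They would form an antichain of size $\kappa$, which is impossible.

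Thus $c$ and $c^-=(Z_0,\rho,-y_0)$ are cells of the signed algebra $\Bbb_\xi'$. No nonzero element forces both of them to have sign $-1$, by (T) over $\rho$. So $k(c)\vee k(c^-)=1$.

Choose $A'\subset\Omega$ of size $\kappa$ disjoint from $A\cup W$. Lemma \ref{embed}, applied to the cells $c_a$ for $a\in A'$, shows that $X(A)$ is forced to embed into $X(A')$. By the same lemma, $k(c)$ forces that $X(A')$ embeds into $\{y_\nu:\nu<\kappa\}$, and $k(c^-)$ forces that it embeds into $\{-y_\nu:\nu<\kappa\}$. Therefore $p$ forces that $X_\kappa$ or $X_\kappa^*$ embeds into $\dot Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By passing to $L$, we may assume that $\GCH$ holds and $\kappa$ is weakly compact. Take an inaccessible $\mu<\kappa$, let $\lambda=\kappa^+$, and force with $\Bbb_\mu$. Then $\kappa$ is weakly inaccessible and $\kappa<2^{\aleph_0}$. By Theorem \ref{main}, it suffices to show that every linear order $K$ of size $\kappa$ in the extension contains $\kappa$, $\kappa^*$ or a real type of size $\kappa$. The argument is standard and uses only the $\mu$-cc and $\mu=\aleph_1$.

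Form a partition tree of $K$. Its root is $K$. Each node with at least two elements is split into two nonempty convex sets. The nodes of a limit level are the nonempty intersections along branches. In each case below we work under a condition which forces that case and decides the ordinals involved.

First assume that all levels below $\kappa$ have size less than $\kappa$. Then they are all nonempty. By the $\mu$-cc, we may identify level $\alpha$ with a subset of a ground model set of size less than $\kappa$. Choose a name for a node of level $\beta$ for each $\beta<\kappa$. Let $A_\beta(\alpha)$ be the small set of possible values for its predecessor at level $\alpha<\beta$.

The tree property in the ground model gives a function $A$ on $\kappa$ such that each proper initial segment of $A$ is an initial segment of some $A_\beta$. In the extension each $A(\alpha)$ is countable. Consider the nodes which lie, together with all their predecessors, in the sets $A(\alpha)$ for their levels. They form a tree of height $\kappa$ with countable levels. By Kurepa's theorem \cite[Proposition 7.9]{Ka}, it has a cofinal branch. This is a strictly decreasing $\kappa$-sequence of convex sets, so $K$ contains $\kappa$ or $\kappa^*$.

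Now let $\delta<\kappa$ be the first level with $\kappa$ nodes. It is a limit ordinal. Fix names for $\kappa$ distinct nodes of this level. Suppose that $\delta$ has uncountable cofinality in the extension. By the $\mu$-cc, for each pair of these names there is $\gamma<\delta$ such that their predecessors at level $\gamma$ are forced to differ. By weak compactness, one $\gamma$ works for all pairs from a set of $\kappa$ names. This contradicts the choice of $\delta$.

So there is a sequence $\langle\delta_n:n\in\omega\rangle$ cofinal in $\delta$. Identify the tree below level $\delta$ with an ordinal less than $\kappa$. For each node of level $\delta$, its predecessors at the levels $\delta_n$ lie in a small ground model subset of this ordinal. There are fewer than $\kappa$ such subsets, and they are countable in the extension. So one countable family $\{I_m:m\in\omega\}$ of convex sets contains these predecessors for $\kappa$ many nodes. Pick one point from each of those nodes. If $x<x'$ are two of these points, then some $I_m$ contains $x$ and lies entirely below $x'$. Hence
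\[
x\mapsto\sum\{2^{-m}:I_m\text{ lies entirely below }x\}
\]
embeds them into $\mathbb{R}$.
\end{proof}

\end{document}
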